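\documentclass[a4paper,11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}

\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\dad}{dad}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}

\title[Infinite dynamic asymptotic dimension]{Amenability and finite asymptotic dimension do not imply finite dynamic asymptotic dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a finitely generated amenable group of asymptotic dimension one which has a free minimal action on the Cantor set of infinite dynamic asymptotic dimension. A second free minimal Cantor action of the same group has dynamic asymptotic dimension one. Both actions are odometers. We deduce corresponding statements for box spaces, tower dimension and diagonal dimension.
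\end{abstract}
\maketitle

\section{Introduction}

Roughly speaking, a free action has dynamic asymptotic dimension at most $d$ if its orbits have asymptotic dimension at most $d$ and the covers witnessing this can be chosen continuously. The notion is due to Guentner, Willett and Yu \cite{GWY17}, who used it to bound the nuclear dimension of groupoid $\mathrm C^*$-algebras. For free Cantor actions of amenable groups it agrees with tower dimension \cite{K20} and with diagonal dimension \cite{LLW23}, and it bounds the degrees in which groupoid homology can be non-zero \cite{BDGW23}.

For a free action of a countable group $\Gamma$ on the Cantor set, the dynamic asymptotic dimension (written $\dad$) is either $\asdim(\Gamma)$ or $\infty$. This dichotomy was proved by Conley, Jackson, Marks, Seward and Tucker-Drob \cite{CJMSTD23}. It was extended to principal ample groupoids by B\"onicke \cite{B23}, and to actions on finite-dimensional spaces by Pilgrim \cite{P23}. It reduces the computation of the invariant to a single question: when is it finite?

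There are two necessary conditions. The group must have finite asymptotic dimension, and the action must be amenable \cite{GWY17}. It has been expected that they are also sufficient, at least for amenable groups; see the introduction of \cite{P22}, which records this expectation together with its counterpart for box spaces. For Cantor actions it has been confirmed for finitely generated virtually nilpotent groups \cite{Ba17,SWZ19}, and for virtually solvable groups of finite Pr\"ufer rank and the lamplighter group \cite{CJMSTD23}. Further evidence comes from principal ample groupoids of polynomial growth \cite{AB26} and, in the Borel setting, from uniformly amenable forests of bounded degree \cite{NV25}. Moreover, the related property of almost finiteness is now known for all free Cantor actions of countably infinite amenable groups \cite{GL26}.

\bigskip

We show that the expectation fails, already in dimension one.

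\begin{thmx}\label{Thm:main}
There is a residually finite amenable group $\Gamma$, generated by two elements and with $\asdim(\Gamma)=1$, which has free minimal actions on Cantor sets $X$ and $Y$ such that
$$\dad(X\rtimes\Gamma)=1\qquad\text{and}\qquad\dad(Y\rtimes\Gamma)=\infty .$$
Here $X$ is a profinite group containing $\Gamma$ as a dense subgroup, and $Y$ is the space of cosets of a Sylow pro-$3$ subgroup of $X$.
\end{thmx}

In particular, the hypothesis of finite dynamic asymptotic dimension in \cite[Theorem~B]{B23} cannot be replaced by amenability, and the dynamic asymptotic dimension of a free minimal Cantor action of an amenable group is not determined by the group. The theorem has the following consequences.

\begin{corx}\label{Cor:main}
Let $\Gamma$, $X$ and $Y$ be as constructed for Theorem \ref{Thm:main}.
\begin{enumerate}
\item The group $\Gamma$ has two decreasing sequences of finite index subgroups, both defining free odometers, whose box spaces have asymptotic dimension $1$ and $\infty$, respectively.
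\item The action on $Y$ has infinite tower dimension, and the inclusion $C(Y)\subseteq C(Y)\rtimes\Gamma$ has infinite diagonal dimension. For $X$ both dimensions equal one.
\item The homology group $H_2(Y\rtimes\Gamma;\FF_3)$ is non-zero, although $\asdim(\Gamma)=1$.
\end{enumerate}
\end{corx}

As in \cite{P22,SWZ19}, the subgroups defining a box space are not required to be normal.

\bigskip

The obstruction for $Y$ is arithmetic. The group $\Gamma$ has a homomorphism onto $\ZZ/3$ which does not lift to $\ZZ$, even on a certain finitely presented cover of $\Gamma$. A one-dimensional cover of $Y$ would lift it to an integer cocycle. Since $Y$ is an inverse limit of finite sets of cardinality prime to $3$, we could sum this cocycle to obtain a lift. Hence $\dad(Y\rtimes\Gamma)>1$, and the dichotomy does the rest.

To make $\Gamma$ amenable and one-dimensional, we choose slowly varying functions on finite quotients and impose relations which make the components of their thickened level sets finite. The difficulty is that this must be done infinitely often without creating an element of order three, since the action on $Y$ has to be free. This is carried out in Section \ref{Sec:step}, and Theorem \ref{Thm:main} is deduced in Section \ref{Sec:dim}. Apart from the dichotomy, the proof uses only standard group theory.

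The construction was suggested by the failure of local-to-global estimates for Urysohn width, discovered by Guth \cite{G17} and developed by Balitskiy and Berdnikov \cite{BB21}. Several of our tools adapt known ones. The path cocycles below are a form of the Magnus embedding. The iterated abelian covers in Lemma \ref{lem:displacement} are modelled on constructive proofs of the Ribes--Zalesski\u{\i} product theorem, such as \cite{AS05}. The finite action in Proposition \ref{prop:collapse} is a variant of the canonical completion of Haglund and Wise \cite{HW08}, and Lemma \ref{lem:graphproduct} is related to the factorisation of finite quotients through torsion-free ones in \cite{S14}.

\section{Making level sets finite}\label{Sec:step}

Let $F$ be the free group on $u,t$ and let $S=\{u^{\pm1},t^{\pm1}\}$. A \emph{word} is a finite sequence in $S$, not necessarily reduced. A \emph{marked group} is a quotient of $F$. An arrow between marked groups always denotes the homomorphism compatible with the quotient maps, and we often use the same letter for a word and the element it represents. The Cayley graph of a marked group $G$ has edges from $x$ to $xs$ for $s\in S$. We write $d$ for its left invariant metric and $B(x,R)$ for the closed balls. The \emph{path of $w=s_1\cdots s_m$ from $x\in G$} is the sequence $x,xs_1,\ldots,xs_1\cdots s_m$.

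Given a set $V$ and a prime $q$, put $C_0(V)=\FF_q[V]$ and $C_1(V)=\FF_q[V\times V]$, with boundary map $\partial(v,v')=v'-v$. The \emph{vertices} of a chain $z\in C_1(V)$ are the entries of the pairs in its support. If $\partial z=v'-v\neq0$, then $v$ and $v'$ are \emph{connected through $z$}: there is a sequence from $v$ to $v'$ in which any two consecutive terms, in some order, form a pair in the support of $z$. Indeed, the coefficients of $\partial z$ sum to zero on each component of the graph formed by this support.

\begin{defi}
Let a group $P$ act on a set $V$ with base point $o$. A \emph{path cocycle modulo $q$} is a map $\kappa\colon P\to C_1(V)$ such that
$$\kappa(gh)=\kappa(g)+g\kappa(h)\quad\text{and}\quad\partial\kappa(g)=go-o\qquad(g,h\in P).$$
A homomorphism $P\to\Lambda$ of marked groups is \emph{admissible} if
\begin{enumerate}
\item $P$ is finitely presented,
\item $\Lambda$ is virtually abelian and has no element of order three, and
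\item there is a path cocycle $P\to C_1(\Lambda)$ modulo some prime $q\neq3$, where $P$ acts on $\Lambda$ by left translation and $o=1$.
\end{enumerate}
\end{defi}

\begin{defi}
Let $G$ be a finite marked group and $f\colon G\to\RR$. Put
$$\Lip(f)=\max\{|f(xs)-f(x)|\mid x\in G,\ s\in S\}.$$
For $\tau\geq0$, let $T_f(\tau)$ be the set of words $w$ for which there is some $x\in G$ such that the values of $f$ on the path of $w$ from $x$ differ by at most $\tau$.
\end{defi}

The set $T_f(\tau)$ contains the empty word and is closed under taking subwords and inverses. Hence the same holds for the set $T_f(\tau)^m$ of concatenations of $m$ of its members. The purpose of this section is to prove the following inductive step.

\begin{thm}\label{Thm:step}
Let $P\to\Lambda$ be admissible, let $\Lambda\to G_-$ be a finite quotient of order divisible by three, and let $n\geq1$. Then there are a finite marked group $G$ with $\Lambda\to G\to G_-$, a function $f\colon G\to\RR$ with $\Lip(f)\leq1/n$, and marked groups
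$$P\to P'\to\Lambda'\to G$$
with the following properties.
\begin{enumerate}
\item The homomorphism $P'\to\Lambda'$ is admissible.
\item The image of $T_f(1)$ in $P'$ is finite.
\item If a word of length at most $n$ is non-trivial in $G_-$, then its order in $G$ is not a power of three.
\end{enumerate}
\end{thm}

For the rest of the section we fix $P$, $\Lambda$, $G_-$ and $n$, and a path cocycle $\kappa\colon P\to C_1(\Lambda)$ modulo $q\neq3$. Choose an integer $\rho\geq2$ such that $P$ is defined by relators of length at most $\rho$, and such that all vertices of $\kappa(s)$ lie in $B(1,\rho)$ for $s\in S$. We count the words $ss^{-1}$ among the relators. Put
$$\varepsilon=\min\{1/n,\,1/(12\rho)\}.$$

\subsection{The choice of the function}

We look for a function which, somewhere along any path from $x$ to $cx$, differs substantially from both of its translates under an element $c$ of order three.

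\begin{lemma}\label{lem:function}
There are a finite marked group $G$ with $\Lambda\to G\to G_-$ satisfying item (3) of Theorem \ref{Thm:step}, and a function $f\colon G\to\RR$ with $\Lip(f)\leq\varepsilon$, such that the following holds. Suppose that $c\in G$ has order three, and that $y_0,\ldots,y_m\in G$ satisfy $y_m=cy_0$ and $d(y_{j-1},y_j)\leq2\rho$ for all $j$. Then for some $j$,
$$|f(y_j)-f(cy_j)|>5\qquad\text{and}\qquad|f(y_j)-f(c^{-1}y_j)|>5 .$$
\end{lemma}

\begin{proof}
Let $A\cong\ZZ^k$ be a normal subgroup of finite index in $\Lambda$ which lies in the kernel of $\Lambda\to G_-$. Put $M=3\cdot2^l$, where $l$ will be large, and let $G=\Lambda/A^M$.

Let $w$ be a word as in item (3). If $w$ has finite order in $\Lambda$, then its order in $G$ is prime to three and greater than one. Otherwise some power of $w$ lies in $A\setminus\{1\}$, and this power has even order in $G$ once $l$ is large. There are only finitely many such words, so item (3) holds for large $l$.

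Next we find the elements of order three in $G$. Suppose $g\in\Lambda$ and $g^3=a^M$ with $a\in A$. Then $g$ commutes with $a^M$. As $A$ is normal and free abelian, $g$ commutes with $a$. Thus $(ga^{-M/3})^3=1$, and admissibility gives $g=a^{M/3}$.

Fix representatives $h$ for the cosets $Ah$, and define $p\colon\Lambda\to A\cong\ZZ^k$ by $p(ah)=a$. Then $p/M$ induces a map
$$\theta=(\theta_1,\ldots,\theta_k)\colon G\to(\RR/\ZZ)^k.$$
By the previous paragraph, for each $c\in G$ of order three there is a non-zero $v\in(\frac13\ZZ/\ZZ)^k$ such that $\theta(cx)=\theta(x)+v$ for all $x$. Writing $\|\cdot\|$ for the distance to the nearest integer, set
$$f(x)=\sum_{i=1}^k100^i\,\|\theta_i(x)\| .$$
The differences $p(xs)-p(x)$ take only finitely many values. So for large $l$ we have $\Lip(f)\leq\varepsilon$, and $\|\theta_i(x)-\theta_i(y)\|\leq\frac1{100}$ whenever $d(x,y)\leq2\rho$.

Let $c$ and $y_0,\ldots,y_m$ be as in the statement, and let $i$ be the largest index with $v_i\neq0$. The sequence $\theta_i(y_j)$ lifts to a real sequence with steps at most $\frac1{100}$, whose end points are at least $\frac13$ apart. Hence some $\theta_i(y_j)$ is within $\frac1{100}$ of one of the points $\frac1{12},\frac5{12},\frac9{12}$. The values of $\|\cdot\|$ at these three points differ pairwise by at least $\frac16$. Therefore
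$$|f(y_j)-f(c^{\pm1}y_j)|\geq100^i\Big(\frac16-\frac2{100}\Big)-\frac12\sum_{i'<i}100^{i'}\geq100^i\Big(\frac16-\frac1{50}-\frac1{198}\Big)>5.\qedhere$$
\end{proof}

We fix $G$ and $f$ as in the lemma and abbreviate $T(\tau)=T_f(\tau)$. Every relator of $P$ belongs to $T(1)$. Let $\kappa_G\colon P\to C_1(G)$ be the push-forward of $\kappa$.

\subsection{Displacement of elements of order three}

We now pass to a larger finite quotient, in which an element of order three cannot be written using only a few words from $T(2)$.

Let $Q$ be any finite marked group with $P\to Q\to G$, and write $\bar x$ for the image of $x\in Q$ in $G$. A \emph{cell} of $Q$ is a pair $(y,Z)$, where $y\in G$ and $Z$ is a connected component of the subgraph of the Cayley graph of $Q$ induced on $\{x\mid d(\bar x,y)\leq3\rho\}$. We say that the cell \emph{contains} the points of $Z$, and denote it by $[y,x]$ for any $x\in Z$. The group $Q$ acts on the finite set $V(Q)$ of cells by $g[y,x]=[\bar gy,gx]$. We take $o=[1,1]$ as base point, so that $xo$ contains $x$.

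If two points $x,x'$ are contained in a common cell, then $x'=xw'$ for a word $w'$ whose path from $1$ in $G$ stays in $B(1,6\rho)$. Since $12\rho\varepsilon\leq1$, this word satisfies
\begin{equation}\label{Eq:cell}
T(\tau)\,w'\subseteq T(\tau+1)\qquad\text{for all }\tau\geq0.
\end{equation}

\begin{lemma}\label{lem:lift}
There is a path cocycle $\kappa_Q\colon P\to C_1(V(Q))$ modulo $q$ such that, for every word $w$, each vertex of $\kappa_Q(w)$ contains a point of the path of $w$ from $1$ in $Q$.
\end{lemma}

\begin{proof}
For $x\in Q$ define $\iota_x\colon B(\bar x,3\rho)\to V(Q)$ by $\iota_x(y)=[y,x]$, and use the same notation for the induced map on chains. If $d(1,x)\leq\rho$, then $\iota_x$ and $\iota_1$ agree on $B(1,2\rho)$. Indeed, for $y$ in this ball a shortest path from $1$ to $x$ projects into $B(y,3\rho)$.

Put $\kappa_Q(s)=\iota_1(\kappa_G(s))$ for $s\in S$. For a word $w=s_1\cdots s_m$ with path $1=x_0,\ldots,x_m$ in $Q$, put
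$$\kappa_Q(w)=\sum_{i=1}^mx_{i-1}\kappa_Q(s_i)=\sum_{i=1}^m\iota_{x_{i-1}}\big(\bar x_{i-1}\kappa_G(s_i)\big).$$
The cocycle identity for words and the assertion about vertices are immediate. If $m\leq\rho$, then all vertices of $\bar x_{i-1}\kappa_G(s_i)$ lie in $B(1,2\rho)$, so $\kappa_Q(w)=\iota_1(\kappa_G(w))$. Thus $\kappa_Q$ vanishes on the relators and descends to $P$. Finally, $\partial\kappa_Q(s)=[\bar s,1]-[1,1]=so-o$.
\end{proof}

\begin{lemma}\label{lem:displacement}
There is a finite marked group $Q$ with $P\to Q\to G$ in which no word from $T(2)^4$ has order three.
\end{lemma}

\begin{proof}
For $Q$ as above, let $Q^+$ be the image of the homomorphism
$$P\to C_1(V(Q))\rtimes Q,\qquad g\mapsto(\kappa_Q(g),g).$$
This is a finite marked group, and the kernel of $Q^+\to Q$ is a $q$-group. So if a word $w$ has order three in $Q^+$, then it has order three in $Q$, and
\begin{equation}\label{Eq:norm}
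(1+w+w^2)\,\kappa_Q(w)=\kappa_Q(w^3)=0 .
\end{equation}
Since balls are connected, $V(G)$ is identified with $G$, and in this case the cocycle of Lemma \ref{lem:lift} is $\kappa_G$.

\medskip
\noindent\textbf{Claim 1:} No word from $T(4)$ has order three in $G^+$.

\begin{proof}[Proof of Claim 1]
Suppose that $w$ is such a word. Choose $x\in G$ such that the values of $f$ on the path of $w$ from $x$ differ by at most $4$. Put $c=xwx^{-1}\in G$ and $z=x\kappa_G(w)$. Then $\partial z=cx-x$ and $z+cz+c^2z=0$.

Each pair in the support of $z$ lies in the $\rho$-ball about a point of the path. In particular, the values of $f$ on the vertices of $z$ differ by at most $4+2\rho\varepsilon\leq5$. Connect $x$ to $cx$ through $z$ by a sequence $y_0,\ldots,y_m$. Its steps have length at most $2\rho$. Every pair in the support of $z$ also occurs in $cz$ or in $c^2z$. So for each $j$, both $y_j$ and one of $c^{-1}y_j$, $cy_j$ are vertices of $z$. This contradicts Lemma \ref{lem:function}.
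\end{proof}

\noindent\textbf{Claim 2:} Let $m\geq1$. If no word from $T(\tau+1)^m$ has order three in $Q$, then no word from $T(\tau)^{2m}$ has order three in $Q^+$.

\begin{proof}[Proof of Claim 2]
Suppose that $w_1w_2$ has order three in $Q^+$, where $w_1,w_2\in T(\tau)^m$. Let $x$ and $c$ be the images in $Q$ of $w_1$ and $w_1w_2$. Let $\gamma_1$ be the path of $w_1$ from $1$, and let $\gamma_2$ be the path of $w_2$ from $x$. Denote by $V_i$ the set of cells containing a point of $\gamma_i$.

For each $i$, the sets $V_i$, $cV_i$ and $c^2V_i$ are pairwise disjoint. Otherwise there are $x',x''\in\gamma_i$ and $j\in\{1,2\}$ such that $x'$ and $c^jx''$ lie in a common cell. Travel along $\gamma_i$ from $x''$ to $x'$, and then inside this cell to $c^jx''$. By \eqref{Eq:cell}, this expresses the element $(x'')^{-1}c^jx''$ of order three by a word from $T(\tau+1)^m$, contrary to the hypothesis.

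Put $z_1=\kappa_Q(w_1)$ and $z_2=x\kappa_Q(w_2)$. The vertices of $z_i$ belong to $V_i$, and \eqref{Eq:norm} reads
$$(1+c+c^2)(z_1+z_2)=0.$$
A pair in the support of $z_1$ cannot occur in $cz_1$ or $c^2z_1$. It therefore occurs in some $c^jz_2$, and then both of its entries lie in $c^jV_2$. Now $\partial z_1=xo-o$, where $xo\in V_2$ and $o\in c^2V_2$ because $\gamma_2$ runs from $x$ to $c$. But a sequence connecting $o$ to $xo$ through $z_1$ can never leave $c^2V_2$. This is a contradiction.
\end{proof}

Claim 1 and two applications of Claim 2 show that $Q=G^{+++}$ has the required property.
\end{proof}

\subsection{Virtually abelian quotients of graph products}

For a finite simple graph $L$, let $W(L)$ be the group with a generator $\ell_e$ for each vertex $e$ of $L$, subject to the relations $\ell_e^q=1$ for all $e$ and $[\ell_e,\ell_{e'}]=1$ for adjacent $e,e'$. The next lemma lets us pass to a virtually abelian quotient while keeping track of the elements of order three. We use that an amalgam of two finite groups acts on a tree with finite stabilisers. Hence its torsion-free subgroups are free, and its torsion elements are conjugate into one of the two factors \cite{Se80}.

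\begin{lemma}\label{lem:graphproduct}
Let $C=\langle c\rangle$ be a group of order three acting on $L$, such that $e$ and $ce$ are distinct and non-adjacent for every vertex $e$. Let $K\subseteq W(L)$ be a normal subgroup of finite index in $\Pi=W(L)\rtimes C$. Then there is a normal subgroup $N\subseteq K$ of $\Pi$ such that $\Pi/N$ is virtually abelian, and such that every $g\in\Pi$ with $g^3\in N$ satisfies one of the following:
\begin{enumerate}
\item $g\in N$, or
\item $gK$ is conjugate in $\Pi/K$ to $cK$ or to $c^{-1}K$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on the number of vertices. If $L$ is empty, take $N=\{1\}$. Otherwise remove the orbit of a vertex $e$ to obtain a graph $L'$, and put $\Pi'=W(L')\rtimes C$. All neighbours of $e$ lie in $L'$. Let $H\subseteq W(L')$ be the subgroup which they generate. Eliminating $\ell_{ce}$ and $\ell_{c^2e}$ from the presentation of $\Pi$ gives
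$$\Pi=\Pi'*_H(H\times\ZZ/q).$$
In particular there is a retraction $\Pi\to\Pi'$, $g\mapsto g'$, which kills $\ell_e$. Let $K'=K\cap\Pi'$, and let $N'\subseteq K'$ be given by the induction hypothesis.

Let $\bar H$ be the image of $H$ in $\Pi'/K'$. The quotient of $\Pi$ by the normal closure of $K'$ is the amalgam of finite groups
$$\Delta=(\Pi'/K')*_{\bar H}(\bar H\times\ZZ/q).$$
It maps onto $\Pi/K$, and it retracts onto $\Pi'/K'$ and onto $\ZZ/q$. Let $R$ be the intersection of the kernels of these three maps. Then $R$ is normal of finite index in $\Delta$ and meets both factors trivially, so it is free. Define
$$N=\ker\big(\Pi\to\Pi'/N'\times\Delta/[R,R]\big).$$
Then $N\subseteq K$, and $\Pi/N$ is virtually abelian.

Suppose that $g^3\in N$, and let $\delta$ be the image of $g$ in $\Delta$. We first show that $\delta R$ contains an element $\delta_0$ with $\delta_0^3=1$. This is clear if $\delta\in R$. Otherwise $R$ has index three in $E=\langle\delta\rangle R$. If $E$ were torsion-free, it would be free, and $E\to E/R\cong\ZZ/3$ would lift to a homomorphism $E\to\ZZ$. This lift would be non-zero on $\delta^3\in[R,R]$, which is impossible. So $E$ contains a non-trivial torsion element. As $R$ is torsion-free, this element has order three, and either it or its inverse lies in $\delta R$.

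Since $q\neq3$, the element $\delta_0$ is conjugate into $\Pi'/K'$. It is therefore conjugate in $\Delta$ to its own image under the retraction onto $\Pi'/K'$, and this image is $g'K'$. It follows that $gK$ is conjugate to $g'K$.

We have $(g')^3\in N'$, so the induction hypothesis applies to $g'$. If $g'$ satisfies (2), then so does $g$. If $g'\in N'$, then $\delta_0=1$ and hence $\delta\in R$. As $R/[R,R]$ is torsion-free, we get $\delta\in[R,R]$ and $g\in N$.
\end{proof}

\begin{prop}\label{prop:collapse}
There is a virtually abelian marked group $\Lambda'$ with $P\to\Lambda'\to G$, such that $\Lambda'$ has no element of order three and the image of $T(1)$ in $\Lambda'$ is finite.
\end{prop}

\begin{proof}
Let $Q$ be given by Lemma \ref{lem:displacement} and put $V=V(Q)$. Call two cells \emph{close} if they contain points $x$ and $x'$, respectively, with $x'\in xT(1)$. This relation is reflexive, symmetric and $Q$-invariant. We note the following:
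\begin{enumerate}
\item[$(*)$] If $c\in Q$ has order three, then there are no cells $v_0,\ldots,v_4$ such that $v_4=cv_0$ and $v_{i-1}$ is close to $v_i$ for $1\leq i\leq4$.
\end{enumerate}
Indeed, suppose there were. Choose points $x_i$ in $v_{i-1}$ and $x_i'$ in $v_i$ with $x_i'\in x_iT(1)$, and put $x_5=cx_1$. Then $x_i'$ and $x_{i+1}$ both lie in $v_i$. By \eqref{Eq:cell}, the element $x_1^{-1}cx_1$ is represented by a word from $T(2)^4$, contrary to the choice of $Q$.

Let $L$ be the graph whose vertices are the ordered pairs of close cells, two distinct pairs being adjacent if their first entries are close. The group $Q$ acts on $L$. By $(*)$, each subgroup of order three acts as required in Lemma \ref{lem:graphproduct}. Put $W=W(L)$.

\medskip
\noindent\emph{A homomorphism to $W\rtimes Q$.}
If $D\subseteq V$ is a set of pairwise close cells, then the generators $\ell_e$ with $e\in D\times D$ commute. So $\ell(z)=\prod_e\ell_e^{z(e)}$ defines a homomorphism $C_1(D)\to W$. If $w\in T(1)$, then the cells containing a point of the path of $w$ from $1$ form such a set $D$.

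Put $\psi(s)=(\ell(\kappa_Q(s)),s)\in W\rtimes Q$ for $s\in S$, and extend $\psi$ multiplicatively to words. By Lemma \ref{lem:lift} and the preceding remarks,
$$\psi(w)=(\ell(\kappa_Q(w)),w)\qquad\text{for all }w\in T(1).$$
The relators lie in $T(1)$, so $\psi$ descends to a homomorphism $P\to W\rtimes Q$. The formula also shows that $\psi(T(1))$ is finite, since $C_1(V)$ and $Q$ are finite.

\medskip
\noindent\emph{An action on a finite set.}
For $v\in V$, let $D(v)$ be the set of cells which are close to a cell close to $v$. For a vertex $e=(v,v')$ of $L$ and $\lambda\in C_0(V)$, define
$$\ell_e\lambda=\begin{cases}\lambda-\partial e&\text{if }\lambda\in C_0(D(v)),\\ \lambda&\text{otherwise.}\end{cases}$$
If $e'$ is equal or adjacent to $e$, then $\partial e'\in C_0(D(v))$. So $\ell_{e'}$ preserves both the subspace $C_0(D(v))$ and its complement in $C_0(V)$. It follows that these maps satisfy the defining relations of $W$. Together with the action of $Q$ on $V$, they define an action of $W\rtimes Q$ on $C_0(V)$.

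Let $\Omega$ be the set of those $\lambda$ which have coefficient sum one and lie in $C_0(D(v))$ for some $v$. This is a finite invariant set containing $o$. An element $c\in Q$ of order three has no fixed point in $\Omega$. Indeed, the support of a fixed point would contain two cells $v_0$ and $cv_0$ in a common set $D(v)$, contradicting $(*)$.

On the other hand, $\psi(P)$ fixes $o$. To see this, note that $so$ and the vertices of $\kappa_Q(s)$ are pairwise close. So when we apply the factors of $\ell(\kappa_Q(s))$ to $so$ one at a time, we are always in the first case of the definition. Hence
$$\psi(s)o=so-\partial\kappa_Q(s)=o .$$

\medskip
\noindent\emph{The quotient.}
Let $K$ be the kernel of the action of $W$ on $\Omega$. It is normal of finite index in $W\rtimes Q$. For each subgroup $C\subseteq Q$ of order three, Lemma \ref{lem:graphproduct} provides a subgroup $N_C\subseteq K$. There is at least one such $C$, because $Q$ maps onto $G_-$. Let $N$ be the intersection of all $Q$-conjugates of all the $N_C$. Then $N$ is normal in $W\rtimes Q$, and the quotient is virtually abelian. Let $\Lambda'$ be the image of $\psi(P)$ in this quotient. We have $P\to\Lambda'\to Q\to G$, and the image of $T(1)$ in $\Lambda'$ is finite.

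Finally, let $g\in\psi(P)$ with $g^3\in N$. Suppose $g\notin W$. Then its image in $Q$ generates a subgroup $C$ of order three. By Lemma \ref{lem:graphproduct}, $g$ acts on $\Omega$ as a conjugate of a generator of $C$. This is impossible, since $g$ fixes $o$. So $g\in W$. Now alternative (2) of the lemma is excluded for every $Q$-conjugate of $g$ and every $C$, whence $g\in N$. Thus $\Lambda'$ has no element of order three.
\end{proof}

\subsection{A new path cocycle}

To be able to repeat the construction we need a path cocycle for $\Lambda'$. We obtain it by a transfer argument, at the price of changing the prime.

\begin{lemma}\label{lem:transfer}
There is a path cocycle $\kappa'\colon P\to C_1(\Lambda')$ modulo some prime $q'\neq3$.
\end{lemma}

\begin{proof}
View $f$ as a function on $\Lambda'$. Consider the equivalence relation on $\Lambda'$ generated by the pairs $(x,y)$ with $d(x,y)\leq\rho$ and $\lfloor2f(x)\rfloor=\lfloor2f(y)\rfloor$. Equivalent points are joined by a path on which the values of $f$ differ by at most $\frac12+2\rho\varepsilon\leq1$. So the class of $x$ is contained in the finite set $xT(1)$. On the path of a relator the values of $f$ differ by less than $\frac12$, so this path meets at most two classes.

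Let $A'$ be a torsion-free subgroup of finite index $m$ in $\Lambda'$ which lies in the kernel of $\Lambda'\to G$. Left translation by $A'$ permutes the classes. It does so freely, because the classes are finite. We can therefore choose a point $b(x)$ in the class of each $x$, depending only on this class, such that $b(ax)=ab(x)$ for $a\in A'$.

Let $q'$ be a prime not dividing $6m$, and work with chains over $\FF_{q'}$. Put $\langle x,y\rangle=\frac12\big((x,y)-(y,x)\big)$. This chain is antisymmetric in $x,y$ and has boundary $y-x$. For a word $w$ with path $x=x_0,\ldots,x_l$ in $\Lambda'$, define
$$k_w(x)=\langle x_0,b(x_0)\rangle+\sum_{i=1}^l\langle b(x_{i-1}),b(x_i)\rangle+\langle b(x_l),x_l\rangle .$$
Then
$$\partial k_w(x)=xw-x,\qquad k_{ww'}(x)=k_w(x)+k_{w'}(xw),\qquad k_w(ax)=ak_w(x)\quad(a\in A').$$
If $w$ is a relator, then $b(x_0),\ldots,b(x_l)$ is a closed walk on at most two points, and so $k_w(x)=0$. Now set
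$$\kappa'(w)=\frac1m\sum_{A'x\in A'\backslash\Lambda'}x^{-1}k_w(x).$$
This is well defined, vanishes on the relators, and has boundary $w-1$. The cocycle identity holds because $x^{-1}k_{w'}(xw)=w\cdot(xw)^{-1}k_{w'}(xw)$, and right multiplication by $w$ permutes the cosets $A'x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:step}]
We take $G$ and $f$ from Lemma \ref{lem:function} and $\Lambda'$ from Proposition \ref{prop:collapse}. It remains to define $P'$. Consider the homomorphism
$$\Phi\colon F\to C_1(\Lambda')\rtimes\Lambda',\qquad w\mapsto(\kappa'(w),w),$$
which factors through $P$. For $w\in T(1)$, the chain $\kappa'(w)$ lies in the $\FF_{q'}$-span of the chains $x\kappa'(s)$, where $s\in S$ and $x$ runs through the finite image of $T(1)$ in $\Lambda'$. Hence $\Phi(T(1))$ is finite.

Let $U\subseteq G$ be a set on which the values of $f$ differ by at most one, and let $x\in U$. The words whose path from $x$ is a loop in $U$ belong to $T(1)$. They represent a subgroup $H_{U,x}\subseteq F$, which is finitely generated because it is the image of the fundamental group of a finite graph. The subgroup $H_{U,x}\cap\ker\Phi$ has finite index in $H_{U,x}$, so it is finitely generated too. Let $P'$ be obtained from $P$ by adding as relators a finite generating set of each of these finitely many intersections.

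Then $P'$ is finitely presented and $\Phi$ factors through it, so $P'\to\Lambda'$ is admissible. Each $H_{U,x}$ has finite image in $P'$. Every word in $T(1)$ has a path from some $x$ to some $y$ inside some $U$, and the words with the same data $(U,x,y)$ lie in one coset of $H_{U,x}$. Thus $T(1)$ has finite image in $P'$.
\end{proof}

\section{The group and its two actions}\label{Sec:dim}

To start the induction, let $\omega=e^{2\pi i/3}$ and let $\Lambda_1=\ZZ[\omega]\rtimes\ZZ$, where the generator $t$ of $\ZZ$ acts as multiplication by $\omega$. This group is torsion-free and virtually abelian. It is generated by $t$ and $u=1\in\ZZ[\omega]$. Reducing the first coordinate modulo $1-\omega$ gives a homomorphism
$$\alpha\colon\Lambda_1\to G_0\coloneqq\ZZ/3,\qquad\alpha(u)=1,\quad\alpha(t)=0.$$
The word
$$r=u\cdot tut^{-1}\cdot t^2ut^{-2}$$
is trivial in $\Lambda_1$. Put $P_1=\langle u,t\mid r^2\rangle$. The path cocycle $F\to C_1(\Lambda_1)$ modulo $2$ with $\kappa(u)=(1,u)$ and $\kappa(t)=(1,t)$ satisfies $\kappa(r^2)=2\kappa(r)=0$. Hence $P_1\to\Lambda_1$ is admissible.

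For $n=1,2,\ldots$, apply Theorem \ref{Thm:step} to $P_n\to\Lambda_n\to G_{n-1}$ and the integer $n$. We obtain a finite group $G_n\to G_{n-1}$, a function $f_n\colon G_n\to\RR$, and marked groups $P_n\to P_{n+1}\to\Lambda_{n+1}\to G_n$. Let
$$X=\varprojlim G_n,$$
and let $\Gamma$ be the image of $F$ in $X$. It is a residually finite group on two generators. Every $G_m$ is a quotient of every $P_n$, so $\Gamma$ is a quotient of every $P_n$. Consequently $r^2=1$ in $\Gamma$, and the image $\Theta_n$ of $T_{f_n}(1)$ in $\Gamma$ is finite. We also write $\alpha$ for the homomorphism $\Gamma\to G_0$.

Let $\Sigma$ be a Sylow pro-$3$ subgroup of $X$. Its image $\Sigma_n$ in $G_n$ is a Sylow $3$-subgroup. Put
$$Y_n=\Sigma_n\backslash G_n,\qquad Y=\Sigma\backslash X=\varprojlim Y_n .$$
The cardinality of each $Y_n$ is prime to three. The group $\Gamma$ acts on $X$ and $Y$ by right translation.

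\begin{lemma}\label{lem:free}
The group $\Gamma$ is infinite, $X$ and $Y$ are Cantor sets, and both actions are free and minimal.
\end{lemma}

\begin{proof}
Let $\gamma\in\Gamma\setminus\{1\}$. For large $n$, it is represented by a word of length at most $n$ and is non-trivial in $G_{n-1}$. By item (3) of Theorem \ref{Thm:step}, its order in $G_n$ is then not a power of three. So $\gamma$ lies in no conjugate of $\Sigma$, and both actions are free.

The same argument shows that $\Gamma$ has no element of order three. Since $\Gamma$ maps onto $\ZZ/3$, it is infinite. Thus $X$ and $Y$ are infinite homogeneous spaces of a metrisable profinite group, and hence Cantor sets. Minimality holds because $\Gamma$ is dense in $X$.
\end{proof}

For a free action of $\Gamma$ on a Cantor set $Z$, the definition of dynamic asymptotic dimension in \cite{GWY17} takes the following form. An \emph{$m$-chain} is a sequence $z_0,\ldots,z_k$ in $Z$ with $z_j\in z_{j-1}B(1,m)$ for all $j$. Then $\dad(Z\rtimes\Gamma)\leq d$ if and only if for every $m$ there are a clopen partition $Z=U_0\sqcup\cdots\sqcup U_d$ and a finite set $\Theta\subseteq\Gamma$, such that $z_k\in z_0\Theta$ for every $m$-chain contained in a single $U_i$. Restricting such partitions to an orbit shows that $\asdim(\Gamma)\leq\dad(Z\rtimes\Gamma)$.

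\begin{prop}\label{prop:upper}
The group $\Gamma$ is amenable, and $\asdim(\Gamma)=\dad(X\rtimes\Gamma)=1$.
\end{prop}

\begin{proof}
Given $m$, let $n\geq4m$ and view $f_n$ as a function on $X$. For $i=0,1$ put
$$U_i=\{x\in X\mid\lfloor2f_n(x)\rfloor\equiv i\bmod2\}.$$
Along a word of length at most $m$, the function $f_n$ changes by at most $\frac14$. So $\lfloor2f_n\rfloor$ is constant on any $m$-chain $x_0,\ldots,x_k$ in $U_i$. Joining consecutive terms by such words gives a path on which the values of $f_n$ differ by at most one. Hence $x_k\in x_0\Theta_n$. This proves $\dad(X\rtimes\Gamma)\leq1$. An infinite finitely generated group has asymptotic dimension at least one, so both dimensions equal one.

For amenability, fix $n$. Given $\tau\in[0,1)$, say that a pair $(x,s)\in G_n\times S$ is \emph{cut} if $\lfloor f_n(x)+\tau\rfloor\neq\lfloor f_n(xs)+\tau\rfloor$. Each pair is cut for a set of $\tau$ of measure at most $1/n$. So we can fix $\tau$ for which at most $4|G_n|/n$ pairs are cut. Delete the corresponding edges from the Cayley graph of $G_n$. For some component $D$ of the remaining graph, at most $4|D|/n$ pairs in $D\times S$ are cut.

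Delete the preimages of these edges from the Cayley graph of $\Gamma$, and let $\widetilde D$ be a component lying over $D$. It is contained in a translate of $\Theta_n$, so it is finite. The map $\widetilde D\to D$ is a covering of connected graphs, so all its fibres have the same size. Therefore at most $4|\widetilde D|/n$ pairs $(\gamma,s)\in\widetilde D\times S$ satisfy $\gamma s\notin\widetilde D$. As $n$ was arbitrary, $\Gamma$ satisfies F{\o}lner's criterion.
\end{proof}

\begin{prop}\label{prop:lower}
We have $\dad(Y\rtimes\Gamma)>1$.
\end{prop}

\begin{proof}
Suppose not. Let $m=18$ be the length of the word $r^2$, and choose $Y=U_0\sqcup U_1$ and $\Theta$ for this $m$. Write $y\sim y'$ if $y$ and $y'$ are joined by an $m$-chain inside $U_0$ or inside $U_1$. The set $\{\gamma\mid y\gamma\sim y\}$ is contained in $\Theta$, and it depends only on which of the points $y\gamma$ with $\gamma\in\Theta$ lie in $U_0$. So it is a locally constant function of $y$.

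Embed $Y$ into $\RR$, and let $b(y)$ be the least point in the class of $y$. By freeness, $b(y)=y\beta(y)$ for a unique $\beta(y)\in\Gamma$, and the map $\beta\colon Y\to\Gamma$ is locally constant. Choose $n$ such that $\beta$ factors through $Y_n$.

For points $y,y'$ in the same orbit, let $\gamma$ be the unique element with $b(y)\gamma=b(y')$. Let $\nu(y,y')\in\{-1,0,1\}$ be the integer representing $\alpha(\gamma)\in\ZZ/3$. Then $\nu$ is antisymmetric and depends only on the classes of $y$ and $y'$. Moreover,
\begin{equation}\label{Eq:lift}
\nu(y,ys)\equiv\alpha(s)-\alpha(\beta(y))+\alpha(\beta(ys))\pmod3 .
\end{equation}
In particular $\nu(y,ys)$ depends only on $s$ and on the image of $y$ in $Y_n$, and we may define
$$\chi(s)=\sum_{y\in Y_n}\nu(y,ys)\in\ZZ\qquad(s\in S).$$
We have $\chi(s^{-1})=-\chi(s)$, so $\chi$ extends to a homomorphism $F\to\ZZ$. Since $\Gamma$ permutes $Y_n$, this homomorphism is given on words by
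$$\chi(s_1\cdots s_l)=\sum_{y\in Y_n}\ \sum_{i=1}^l\nu(ys_1\cdots s_{i-1},\,ys_1\cdots s_i).$$

Apply this to the word $r^2$. Its path from any point of $Y$ is closed, and any two points of this path which lie in the same $U_i$ are equivalent. So the path meets at most two classes, and each inner sum vanishes by antisymmetry. Hence $6\chi(u)=\chi(r^2)=0$. On the other hand, summing \eqref{Eq:lift} over $Y_n$ gives
$$\chi(u)\equiv|Y_n|\,\alpha(u)=|Y_n|\not\equiv0\pmod3.$$
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:main}]
In view of Lemma \ref{lem:free} and Proposition \ref{prop:upper}, only the value of $\dad(Y\rtimes\Gamma)$ remains to be determined. By \cite[Theorem~B]{B23} applied to transformation groupoids (see also \cite{CJMSTD23,P23}), if a free action of a countable group on the Cantor set has finite dynamic asymptotic dimension, then this dimension equals the asymptotic dimension of the group. Since $\asdim(\Gamma)=1$, Proposition \ref{prop:lower} forces $\dad(Y\rtimes\Gamma)=\infty$.
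\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:main}]
(1) The spaces $X$ and $Y$ are the odometers defined by the preimages in $\Gamma$ of the subgroups $\{1\}\subseteq G_n$ and $\Sigma_n\subseteq G_n$, respectively. By \cite[Theorem~D]{P22}, if a decreasing sequence of finite index subgroups defines a free odometer, then its dynamic asymptotic dimension equals the asymptotic dimension of the associated box space.

(2) For free actions of countably infinite amenable groups on the Cantor set, dynamic asymptotic dimension equals tower dimension by \cite[Section~5]{K20}, and tower dimension equals diagonal dimension by \cite[Section~5]{LLW23}.

(3) The group in question is $H_2(\Gamma;C(Y,\FF_3))$. The class of $u$ in $H_1(\Gamma;\ZZ)$ has order $3$ or $6$, because $r^2=1$ and $\alpha(u)=1$. Thus $H_2(\Gamma;\FF_3)\neq0$ by the universal coefficient theorem. Since the numbers $|Y_n|$ are invertible in $\FF_3$, averaging over the sets $Y_n$ defines an invariant projection of $C(Y,\FF_3)$ onto the constant functions. So $H_2(\Gamma;\FF_3)$ is a direct summand of $H_2(\Gamma;C(Y,\FF_3))$.
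\end{proof}

\begin{rem}
Two variants of the problem are not settled by this construction. First, the subgroups defining $Y$ come from Sylow subgroups, and we do not obtain an infinite-dimensional box space along normal subgroups. Second, the proof of Proposition \ref{prop:lower} uses that the partition is clopen. It does not decide whether free Borel actions of amenable groups of finite asymptotic dimension have finite Borel asymptotic dimension in the sense of \cite{CJMSTD23}.
\end{rem}

\end{document}
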